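\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{local}[theorem]{Local Notation}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\RO}{RO}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\colim}{colim}
\newcommand{\Mod}{\mathsf{Mod}}
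\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\gen}{\mathsf{g}}
\newcommand{\bor}{\mathsf{b}}
\newcommand{\tate}{\mathsf{t}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\wE}{\widetilde{\mathsf{E}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}

\begin{document}

\title{Invertible modules over connective equivariant ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact Lie group $G$ and every connective commutative ring $G$-spectrum $R$, we describe the Picard group of $R$-modules in terms of the Green functor $\ul\pi_0R$.

An invertible module has a degree and an inertia character at each prime ideal of each ring $\pi_0\Phi^HR$. These invariants determine it up to a line bundle on $\Spec\pi_0^GR$. We list the relations that they satisfy, and prove that the only further obstruction to realizing them is a class in $H^2_{\mathrm{et}}(\Spec\pi_0^GR;\Gm)$.

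The obstruction can be nonzero, but it vanishes for genuine $G$-$S$-modules over any connective commutative ring spectrum $S$. The case $G=C_{p^n}$, $S=\ZZ$ recovers the Picard group computed for odd $p$ by Ayala, Mazel-Gee and Rozenblyum. We also give computations for connective $K$-theory, topological Hochschild homology, and rings of integers with Galois action.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}

Let $G$ be a compact Lie group and let $R$ be a commutative ring in genuine $G$-spectra. The natural gradings for $R$-cohomology are the invertible $R$-modules, so one would like to know the group $\Pic(R)$ that they form. When $G$ is trivial and $R$ is connective, an invertible module amounts to a line bundle on $\Spec\pi_0R$ and a locally constant degree \cite{BR,MS}.

For nontrivial $G$ the answer is richer. Ayala, Mazel-Gee and Rozenblyum study the category $\Mod^{\gen G}_S=\Sp^{\gen G}\otimes\Mod_S$ of genuine $G$-$S$-modules; for $S=\ZZ$ its objects are Kaledin's derived Mackey functors. Their \cite[Theorem C]{AMR} gives an isomorphism
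\begin{equation}\label{eq.AMR}
\Pic\bigl(\Mod_\ZZ^{\gen C_{p^n}}\bigr)\cong\ZZ^{n+1}\oplus\bigoplus_{s=1}^n(\ZZ/p^{s})^\times/\{\pm1\}
\end{equation}
for odd primes $p$, and they propose the problem of treating other finite groups and other coefficients. We treat all compact Lie groups and all connective coefficients. Moreover, we allow the coefficients to be equivariant themselves, with no assumption of finiteness, norms, or trivial action.

So let $R$ be connective. A \emph{point} $x$ of $R$ is a closed subgroup $H$ together with a prime ideal of $\pi_0\Phi^HR$. It has a residue field $\kappa(x)$ and an \emph{inertia group} $I(x)$, which consists of the elements of the Weyl group of $H$ that fix $x$ and act trivially on $\kappa(x)$. The fiber at $x$ of an invertible module is a line in some degree $d(x)$, on which $I(x)$ acts by a character $e_x$. We call $(d,e)$ the \emph{type} of the module.

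The inertia groups govern the relations among these invariants. If $x$ has residue characteristic $p$, then each $p$-toral subgroup $Q\le I(x)$ determines another point $x_Q$. We call a type \emph{admissible} if it satisfies three conditions at each point (Definition \ref{defn.adm}):
\begin{itemize}
\item the function $Q\mapsto d(x_Q)$ satisfies the Borel--Smith relations;
\item for $Q$ elementary, the ratio $e_x/e_{x_Q}$ is the character of an explicit Euler class;
\item near $x$, elements of $p$-power order act by a sign determined by $d$.
\end{itemize}
The admissible types form an abelian group $\Adm(R)$, whose definition involves only the Green functor $\ul\pi_0R$.

\begin{maintheorem}[Theorem \ref{thm.main}]\label{intro.A}
For every compact Lie group $G$ and every connective commutative ring $G$-spectrum $R$, there is a natural exact sequence
\[
0\longrightarrow\Pic(\pi_0^GR)\longrightarrow\Pic(R)\xrightarrow{(d,e)}\Adm(R)\xrightarrow{\ \partial\ }H^2_{\mathrm{et}}(\Spec\pi_0^GR;\Gm).
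\]
In particular, $\Pic(R)\cong\Adm(R)$ when $\pi_0^GR$ is strictly henselian.
\end{maintheorem}

The substance of the theorem is that every admissible type is realized \'etale locally on $\Spec\pi_0^GR$. We build a realization one stratum at a time, beginning with $G$. At a single point of a stratum, we use a representation of a Sylow subgroup of the inertia group and then apply a transfer. The rings $\pi_0\Phi^HR$ need not be integral over $\pi_0^GR$, so these pointwise solutions must still be glued even when $\pi_0^GR$ is strictly henselian. They can be glued because the relevant transfer ideal is then henselian.

\subsection{Computations}

In the setting of \cite{AMR} the obstruction vanishes. Write $A(G)$ for the Burnside ring, and $S_G$ for the inflation of a ring spectrum $S$, so that $\Mod_{S_G}=\Mod_S^{\gen G}$.

\begin{maintheorem}[Theorem \ref{thm.inflated}]\label{intro.B}
For every compact Lie group $G$ and every connective commutative ring spectrum $S$, there is a short exact sequence
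\[
0\longrightarrow\Pic(A(G)\otimes\pi_0S)\longrightarrow\Pic(\Mod^{\gen G}_S)\longrightarrow\Adm(S_G)\longrightarrow0.
\]
\end{maintheorem}

Here are some rings that are not inflated. For a finite $p$-group $P$, let $\BS(P)$ be the group of functions $Q\mapsto\dim V^Q$ with $V\in\RO(P)$, and let $\BS_0(P)$ be the subgroup of those that vanish at the trivial subgroup.

\begin{maintheorem}[Examples \ref{ex.ku} and \ref{ex.numbers}]\label{intro.C}
Let $p$ be any prime and $G$ a finite $p$-group.
\begin{enumerate}
\item We have $\Pic(\tau_{\ge0}KU_G)\cong\Pic(RU(G))\oplus\BS(G)$.
\item Let $G=C_{p^n}$, and let $k$ be a commutative ring with connected spectrum in which $p$ is not a unit. Then $\Pic(\mathrm{THH}(k))\cong\Pic(\mathbb W_{n+1}(k))\oplus\ZZ^{n+1}$, where $\mathbb W_{n+1}$ denotes the $p$-typical Witt vectors of length $n+1$.
\item Let $F'/F$ be a Galois extension of number fields with group $G$, and let $\ul{\cO_{F'}}$ be the fixedpoint Green functor. Write $I_v\le D_v$ for inertia and decomposition groups at a finite place $v$ of $F$. There is an exact sequence
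\[
0\to\mathrm{Cl}(F)\to\Pic(\ul{\cO_{F'}})\to\ZZ\oplus\bigoplus_{v\nmid p}\ZZ/|I_v|\oplus\bigoplus_{v\mid p}\BS_0(I_v)^{D_v}\to0.
\]
\end{enumerate}
\end{maintheorem}

\subsection{Miscellaneous remarks}

\begin{remark}
The map $\partial$ can be nonzero. Let a generator of $C_4$ act on $\CC$ by conjugation, and let $R=\ul\CC$ be the fixedpoint Green functor. It has one point, with inertia group $C_2$, and degree $0$ with the sign character is an admissible type. A realization would give an antilinear automorphism of a complex line with square $-1$, which does not exist. So $\partial$ sends this type to the class of the quaternions over $\pi_0^{C_4}R=\RR$.
\end{remark}

\begin{remark}
We construct $\partial$ as the class of a gerbe and do not give a general cocycle formula for it. We also do not choose coordinates on $\Pic(\pi_0^GR)$, as is done in the second half of \cite[Theorem C]{AMR} in order to locate the representation spheres in \eqref{eq.AMR}.
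\end{remark}

\subsection{Relations with existing literature}

For the sphere spectrum, the kernel of the dimension function is $\Pic(A(G))$ by tom Dieck--Petrie \cite{tDP} and Fausk--Lewis--May \cite{FLM}. Theorem \ref{thm.kernel} adapts their argument; see also Keyes--Sawdy \cite{KS}. Bauer determined the possible dimension functions for finite groups \cite{Ba2} and studied them for compact Lie groups \cite{Ba1}. Proposition \ref{prop.linear} is in the spirit of his linearity results. Angeltveit \cite{An} treats all finite cyclic groups. For finite $G$, Krause \cite{Kr} describes $\Pic(\Mod_S^{\gen G})$ inductively through stable module categories and shows that it depends only on $\pi_0S$. Our induction over strata follows his and that of \cite{tDP}, and Proposition \ref{prop.postnikov} extends his invariance result.

For finite $G$ and constant Green functors, invertible modules are known as endotrivial complexes. They were classified over fields by Miller \cite{Mi} and over noetherian rings by G\'omez--Miller \cite{GM}; see also Grodal--Smith \cite{GS}. Our transfer argument is a form of the Green correspondence, a standard tool in that subject. The relations on degrees and the use of Euler classes go back to Smith and Borel \cite{Bo}.

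In all of these classifications the Weyl groups act trivially on the rings $\pi_0\Phi^HR$. To our knowledge, the treatment of general $R$ by inertia groups and the obstruction $\partial$ are new, even for finite $G$. The cohomology computation \cite[Theorem D]{AMR}, which we do not address, has been extended to all finite cyclic groups by Zhang \cite{Zh}.

\subsection{Outline}

Part \ref{part.one} concerns the invariants of an invertible module.
\begin{itemize}
\item[\S\ref{sec.types}:] We define points, types and admissibility.
\item[\S\ref{sec.kernel}:] We classify the modules of trivial type and construct the obstruction class.
\item[\S\ref{sec.local}:] We prove that the type of an invertible module is admissible.
\end{itemize}
Part \ref{part.two} concerns the existence of invertible modules.
\begin{itemize}
\item[\S\ref{sec.extension}:] We extend a realization across a stratum, locally on that stratum.
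\item[\S\ref{sec.main}:] We prove Theorem \ref{intro.A}.
\item[\S\ref{sec.computations}:] We prove Theorems \ref{intro.B} and \ref{intro.C}, and recover \eqref{eq.AMR}.
\end{itemize}

\subsection{Notation and conventions}

We use the following standard facts freely; see \cite{LMS,tD}.
\begin{enumerate}
\item Subgroups are closed, and $W(H)=N(H)/H$. We write $\Phi^H_\gen\colon\Sp^{\gen G}\to\Sp^{\gen W(H)}$ for geometric fixedpoints and $\Phi^H$ for its underlying spectrum. These functors are symmetric monoidal, preserve colimits and connectivity, and are jointly conservative.

\item A \emph{$G$-ring} is a commutative algebra in $\Sp^{\gen G}$. Its compact modules are its dualizable modules. So a compact module is invertible if its geometric fixedpoints are, and $\Pic$ commutes with filtered colimits of $G$-rings. We put $R(H)=\pi_0^HR$ and $\ol R(H)=\pi_0\Phi^HR$. For an ordinary ring $A$, we put $H^2(A)=H^2_{\mathrm{et}}(\Spec A;\Gm)$.

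\item If $X$ is connective and $\cF$ is a family, then $\pi_0^H(\wE\cF\otimes X)$ is the quotient of $\pi_0^HX$ by the transfers from subgroups in $\cF$. In particular, $\pi_0\Phi^HX$ is the quotient by all proper transfers. If every $\Phi^HX$ is connective then so is $X$, by isotropy separation and induction on $H$.

\item For $u\in\pi_*^HX$, the double coset formula \cite[IV.6]{LMS} reads
\begin{equation}\label{eq.dc}
\res^G_H\tr_H^Gu=\sum_{w\in W(H)}wu+\sum_in_i\tr_{L_i}^H\res_{L_i}(g_iu).
\end{equation}
The first sum is omitted if $W(H)$ is infinite. The second is finite, with $n_i\in\ZZ$ and $L_i=H\cap g_iHg_i^{-1}\ne H$.

\item Let $p$ be a prime or $0$, and put $\FF_0=\QQ$. A group $P$ is \emph{$p$-toral} if its identity component is a torus and $\pi_0P$ is a $p$-group (trivial if $p=0$). Then $\chi(M)=\chi(M^P)$ in $\FF_p$ for every closed $P$-manifold $M$. Every compact Lie group $W$ has a \emph{Sylow subgroup}: a $p$-toral subgroup $P$ to which all others are subconjugate. The group $N(P)/P$ is finite, and both its order and $\chi(W/P)$ are nonzero in $\FF_p$. Elements of $p$-power order in $\pi_0W$ lift to elements of $p$-power order in $W$.

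\item A statement holds for \emph{generic} $K\le H$ if it holds for all $K\le H$ that are not subconjugate to a member of some finite set of proper subgroups of $H$. This includes $K=H$. Each $H$-manifold $G/L$ has finitely many orbit types. Hence it does not matter whether conjugacy is taken in $H$ or in $G$, and $N(K)\le N(H)$ for generic $K\le H$. We write $g\mapsto[g]$ for the resulting map $W(K)\to\pi_0W(H)$.

\item Finitely generated families of subgroups satisfy the descending chain condition. Indeed, a proper inclusion decreases the multiset of pairs $(\dim H,|\pi_0H|)$ of maximal conjugacy classes, in the well-founded multiset order.
\end{enumerate}

\part{The type of an invertible module}\label{part.one}

\section{Points and types}\label{sec.types}

In this section, we define the group $\Adm(R)$.

\begin{local}
In this section and the next, $R$ is a connective $G$-ring.
\end{local}

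\begin{definition}
A \emph{point} of $R$ is a pair $x=(H,\mathfrak p)$ with $H\le G$ and $\mathfrak p\in\Spec\ol R(H)$. We call $H$ its \emph{level}, and write $\kappa(x)$ for its residue field. For $H\le H'$ and $a\in R(H')$, we write $a(x)$ for the image of $a$ in $\kappa(x)$. The group $G$ acts on points by conjugation. The \emph{inertia group} of $x$ is the open subgroup
\[
I(x)=\{g\in W(H):(ga)(x)=a(x)\text{ for all }a\in R(H)\}.
\]
Thus $g\in I(x)$ if and only if $x$ kills the ideal $\mathfrak i_g$ generated by the elements $ga-a$. We call the set of such $x$ the \emph{fixed locus} of $g$.
\end{definition}

\begin{definition}\label{defn.type}
A \emph{type} $\theta=(d,e)$ on $R$ assigns to each point $x$ an integer $d(x)$ and a character $e_x\colon\pi_0I(x)\to\kappa(x)^\times$, subject to two conditions.
\begin{itemize}
\item[(T1)] The assignment is invariant under conjugation by $G$.
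\item[(T2)] For each point $x$, of level $H$, there are elements $b$ and $(a_w)_{w\in\pi_0W(H)}$ of $R(H)$, with $b(x)\neq0$, that have the following property. For generic $K\le H$, every point $y$ of level $K$ with $b(y)\ne0$ satisfies
\[
d(y)=d(x)\qquad\text{and}\qquad e_y(g)=a_{[g]}(y)/b(y)\quad\text{for all }g\in I(y).
\]
\end{itemize}
Types form an abelian group, by adding degrees and multiplying characters.
\end{definition}

For finite $G$, condition (T2) says that $d$ is locally constant on each $\Spec\ol R(H)$ and that $y\mapsto e_y(g)$ is a regular function on the reduced fixed locus of $g$.

\begin{observation}\label{obs.pullback}
Types pull back along maps of connective $G$-rings, along restriction to a subgroup, and from $R$ to the $W(H)$-ring $\Phi^H_\gen R$. In each case a point of the new ring gives a point of $R$, with compatible maps of inertia groups and residue fields.
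\end{observation}

\begin{observation}
Let $X$ be an invertible $R$-module. Then $\Phi^HX\otimes_{\Phi^HR}\ol R(H)$ is a line bundle $\cL_H(X)$ placed in a locally constant degree, with a semilinear action of $\pi_0W(H)$. Its fiber at $x$ gives a degree $d(x)$ and a character $e_x$. Locally on $\Spec\ol R(H)$, the module $\Phi^HX$ is free on a generator of degree $d(x)$.

These data clearly satisfy (T1). To check (T2), shift so that $d(x)=0$. Choose $u\in\pi_0\Phi^HX$ and $v\in\pi_0\Phi^HX^{-1}$ with $(uv)(x)\ne0$. They lift to $\pi_0^H(\wE\cF\otimes X^{\pm1})$ for a family $\cF$ generated by finitely many proper subgroups of $H$. Let $b,a_w\in R(H)$ lift the products $uv$ and $(wu)v$. At a point $y$ of level $K\le H$ with $K\notin\cF$ and $b(y)\ne0$, the element $u$ generates the fiber. This gives both equations of (T2).

We say that $X$ \emph{realizes} the type $(d,e)$. Realization is compatible with tensor products and with Observation \ref{obs.pullback}.
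\end{observation}

\begin{lemma}\label{lem.compact}
Let $R'=\colim R_i$ be a filtered colimit of connective $R$-algebras. A type $\theta$ on $R$ that is realized over $R'$ is realized over some $R_i$.
\end{lemma}

\begin{proof}
A realization descends to an invertible module over some $R_i$. After dividing by its type and renaming, we may assume that $\theta$ is trivial over $R'$. We must show that it is trivial over some $R_i$.

Fix $H$, and choose finitely many data $(x,b,a_w)$ as in (T2) so that the elements $b$ generate the unit ideal of $\ol R(H)$. Triviality of $\theta$ at level $H$ over an $R$-algebra $S$ means that
\begin{itemize}
\item $b$ is nilpotent in $\ol S(H)$ whenever $d(x)\ne0$, and
\item each $b(a_w-b)$ is nilpotent in $\ol S(H)/\mathfrak i_w$, with $\mathfrak i_w$ formed in $\ol S(H)$.
\end{itemize}
This holds for $R'$, hence for all sufficiently large $i$. The finitely many equations expressing it, and the equation showing that the $b$ generate the unit ideal, hold in $R_i(H)$ modulo transfers from finitely many proper subgroups. A point $y$ of $R_i$ of generic level $K\le H$ kills these transfers, and it kills $\mathfrak i_{[g]}$ for $g\in I(y)$. By (T2), $\theta$ is trivial at $y$.

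Now take a minimal finitely generated family $\cF$ such that, for some $i$, the type is trivial over $R_i$ at all levels outside $\cF$. If $\cF$ had a maximal member $H$, the previous paragraph would produce a smaller such family. So $\cF$ is empty.
\end{proof}

\begin{notation}\label{notn.fixed}
Let a compact Lie group $W$ act through $\pi_0W$ on an ordinary commutative ring $k$. We define $W$-rings
\[
\bor k=F(\sE W_+,k),\qquad \ul k=\tau_{\ge0}\bor k,\qquad \tate k=\wE W\otimes\bor k.
\]
So $\ul k$ is the Eilenberg--Mac Lane ring with $\ul k(Q)=k^Q$, and $\pi^Q_{-*}\tate k$ is the Tate cohomology $\widehat H^*(Q;k)$. We have
\[
\pi_0^Q(\wE W\otimes\ul k)=\pi_0^Q\tate k=k^Q/J_Q,
\]
where $J_Q$ is the image of the trace if $Q$ is finite and is zero otherwise. For a connective $W$-ring $S$, an equivariant ring map $S(1)\to k$ induces a map $S\to\ul k$. We write $\bor X$ and $\tate X$ for base changes to $\bor k$ and $\tate k$. A dualizable $\bor k$-module is Borel complete, and so is determined by its underlying module with $W$-action.
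\end{notation}

\begin{observation}\label{obs.local}
Suppose that $k$ is local and that $W$ acts trivially on its residue field $\kappa$, of characteristic $p$. Then $k^Q$ is local, and on residues the transfer from $L$ to $Q$ is multiplication by $\chi(Q/L)$. So $\pi_0\Phi^Q\ul k$ is a local ring if $Q$ is $p$-toral, and is zero otherwise. The degree of a type on $\ul k$ is therefore a function $d(Q)$ of the $p$-toral subgroup $Q\le W$.
\end{observation}

\begin{notation}\label{notn.xQ}
Let $x=(H,\mathfrak p)$ be a point of $R$ of residue characteristic $p$. Put $k=\ol R(H)_{\mathfrak p}$, and consider the map $\Phi^H_\gen R\to\ul k$ of $I(x)$-rings. For a $p$-toral subgroup $Q=K/H\le I(x)$, let $x_Q$ be the image of the closed point of level $Q$. Explicitly, it is the point of level $K$ given by the kernel of $R(K)\to\kappa(x)$. Thus $\kappa(x_Q)\subseteq\kappa(x)$, and the normalizer of $Q$ in $I(x)$ maps to $I(x_Q)$.
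\end{notation}

\begin{definition}\label{defn.adm}
A group $E$ is \emph{elementary} at $p$ if it is a nontrivial elementary abelian $p$-group ($p>0$) or a nontrivial torus ($p=0$). Its \emph{hyperplanes} are its subgroups of index $p$, respectively its subtori of codimension one. For each hyperplane $M$, choose a nonzero $\ell_M\in E^\vee=\mathrm{Hom}(E,U(1))\otimes\FF_p$ that vanishes on $M$. Put $\nu=1$ if $p=2$ and $\nu=2$ otherwise.

A type $(d,e)$ is \emph{admissible} if the following hold at every point $x$, where $p$ is the residue characteristic of $x$.
\begin{itemize}
\item[(A1)] For each elementary $E\le I(x)$, the numbers $m(M)=(d(x_M)-d(x_E))/\nu$ are integers, and
\[
d(x)-d(x_E)=\nu\sum_Mm(M).
\]
If $p=2$ and $Q\le I(x)$ is $C_4$ or $Q_8$, with subgroup $Z$ of order $2$, then $|Q|/2$ divides $d(x)-d(x_Z)$.
\item[(A2)] For each elementary $E\le I(x)$ and each $g\in I(x)$ normalizing $E$,
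\[
e_x(g)=\omega(g)\,e_{x_E}(g).
\]
Here $\omega(g)\in\FF_p^\times$ is defined by $\varepsilon\circ c_g=\omega(g)\varepsilon$, where $c_g(h)=ghg^{-1}$ and $\varepsilon=\prod_M\ell_M^{m(M)}$ lies in the fraction field of $\mathrm{Sym}(E^\vee)$.
\item[(A3)] Let $p>0$ and let $g\in I(x)$ have $p$-power order. Then
\[
e_y(g)=(-1)^{d(x)-d(x_{\langle g\rangle})}
\]
for every generization $y$ of $x$ in the fixed locus of $g$.
\end{itemize}
Only finitely many $m(M)$ are nonzero by (T2), and $\omega(g)$ exists by (T1). We write $\Adm(R)$ for the group of admissible types. The pullbacks of Observation \ref{obs.pullback} preserve admissibility.
\end{definition}

\section{Modules of trivial type}\label{sec.kernel}

In this section, we identify the kernel in Theorem \ref{intro.A} and draw two consequences. Put $A=R(G)$. The retracts of finite sums of copies of $R$ form a symmetric monoidal homotopy category equivalent to that of finitely generated projective $A$-modules. This gives an injection $\Pic(A)\to\Pic(R)$.

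\begin{theorem}\label{thm.kernel}
An invertible $R$-module lies in $\Pic(A)$ if and only if its type is trivial.
\end{theorem}

\begin{proof}
A module in $\Pic(A)$ clearly has trivial type. Conversely, let $X$ have trivial type. Then $X$ and $X^{-1}$ have connective geometric fixedpoints, so they are connective. It suffices to show that the products $uv$ with $u\in\pi_0^GX$ and $v\in\pi_0^GX^{-1}$ generate the unit ideal, since then $X$ and $X^{-1}$ are retracts of finite sums of copies of $R$.

Let $\mathfrak m\subset A$ be a maximal ideal. Choose $H$ minimal such that $\tr_H^Ga\notin\mathfrak m$ for some $a\in R(H)$. By minimality, the transfer induces a nonzero $A$-linear map $\ol R(H)\to A/\mathfrak m$. So there is a point $x$ of level $H$ over $\mathfrak m$. Since $(\tr_H^Ga)(x)\ne0$, formula \eqref{eq.dc} shows that $W=W(H)$ is finite and that $\sum_w(wa)(x)\ne0$. The summand depends only on the coset $Iw$, where $I=I(x)$, so $|I|\ne0$ in $\kappa(x)$.

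Choose $u_0\in\pi_0^HX$ with $u_0(x)\neq0$. Since $e_x$ is trivial, for $s\in R(H)$ we have
\[
\tr_H^G(su_0)(x)=|I|\sum_{w\in I\backslash W}(ws)(x)\cdot(wu_0)(x).
\]
The ring homomorphisms $s\mapsto(ws)(x)$ in this sum are distinct, hence linearly independent. So some $u\in\pi_0^GX$ has $u(x)\ne0$. Likewise some $v\in\pi_0^GX^{-1}$ has $v(x)\ne0$, and then $uv\notin\mathfrak m$.
\end{proof}

\begin{prop}\label{prop.postnikov}
The map $\Pic(R)\to\Pic(\tau_{\le0}R)$ is an isomorphism.
\end{prop}

\begin{proof}
By Theorem \ref{thm.kernel}, a map of connective $G$-rings that is an isomorphism on $\ul\pi_0$ is injective on Picard groups. For surjectivity put $R_n=\tau_{\le n}R$. By \cite[Corollary 7.4.1.28]{HA}, $R_n$ is the pullback of two sections
\[
R_{n-1}\longrightarrow R_{n-1}\oplus\Sigma^{n+1}\ul\pi_nR\longleftarrow R_{n-1}
\]
of the projection. A pullback square of connective $\mathbb E_\infty$-rings with $\pi_0$-surjective maps induces a pullback square of categories of bounded below modules \cite[Theorem 16.2.0.2]{SAG}. The same holds for our square of $G$-rings, because the unit and counit of the comparison can be tested on geometric fixedpoints. By injectivity, the two base changes of an invertible $R_{n-1}$-module are equivalent. So it lifts to an invertible $R_n$-module.

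Given an invertible $R_0$-module $X_0$, choose successive lifts $X_n$ and put $X=\lim X_n$. The module $X_0$ is bounded below, and the fiber of $X_n\to X_{n-1}$ is $X_0\otimes_{R_0}\Sigma^n\ul\pi_nR$. So $X$ is bounded below and the connectivity of $X\to X_n$ tends to infinity. Hence $X\otimes_RR_0\simeq X_0$. Construct $X'$ from $X_0^{-1}$ in the same way.

Base change to $R_0$ preserves the lowest homotopy Mackey functor of a bounded below module. Therefore $Z=X\otimes_RX'$ is connective and has $\ul\pi_0Z\cong\ul\pi_0R$. The cofiber of the resulting map $R\to Z$ is bounded below and vanishes after base change to $R_0$, so it is zero. Thus $X$ is invertible.
\end{proof}

\begin{definition}
For a flat $A$-algebra $A'$, put $R_{A'}=\tau_{\le0}R\otimes_AA'$. A type is \emph{locally realizable} if it is realized over $R_{A'}$ for every strict henselization $A'$ of $A$.
\end{definition}

\begin{prop}\label{prop.gerbe}
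A locally realizable type $\theta$ has a class $\partial\theta\in H^2(A)$ that vanishes if and only if $\theta$ is realized over $R$. This class is additive in $\theta$ and natural in $R$, and its image in each $H^2(\ol R(H))$ is zero.
\end{prop}

\begin{proof}
To an \'etale $A$-algebra $A'$, assign the space of invertible $R_{A'}$-modules of type $\theta$. Each such module has endomorphism spectrum $A'$, so this is a groupoid with automorphism groups $(A')^\times$. Modules satisfy \'etale descent \cite[\S D.3]{SAG}. Types can be compared on an \'etale cover, since every point lifts to the cover with the same inertia group. So these groupoids form a stack.

This stack is locally nonempty by Lemma \ref{lem.compact} and locally connected by Theorem \ref{thm.kernel}. Thus it is a $\Gm$-gerbe, and we let $\partial\theta$ be its class. The first assertion follows from Proposition \ref{prop.postnikov}. Tensor product and base change give morphisms of gerbes, which proves additivity and naturality. Finally, $X\mapsto\cL_H(X)$ gives a morphism to the trivial gerbe of line bundles on $\Spec\ol R(H)$.
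\end{proof}

\section{The admissibility relations}\label{sec.local}

In this section, we compare invertible modules with representation spheres of $p$-toral groups. The following result is proved at the end of the section.

\begin{theorem}\label{thm.necessary}
The type of an invertible module over a connective $G$-ring is admissible.
\end{theorem}

\begin{local}
In this section, $k$, $\kappa$ and $p$ are as in Observation \ref{obs.local}.
\end{local}

\begin{lemma}\label{lem.model}
Let $P$ be a nontrivial $p$-toral group, and let $S$ be one of the $P$-rings $\ul k$ and $\wE P\otimes\ul k$. Let $X$ be an invertible $S$-module. Suppose that $V\in\RO(P)$ satisfies $\dim V^Q=d(Q)$ whenever $\Phi^QS\ne0$. Then $X\simeq S^V\otimes S$.
\end{lemma}

\begin{proof}
After twisting, we may assume that $V=0$. Then $X$ and $X^{-1}$ are connective. Choose $u\in\pi_0^PX$ and $v\in\pi_0^PX^{-1}$ that do not vanish at the closed point of level $P$. Then $uv$ is a unit of the local ring $S(P)$, so $u\colon S\to X$ is an equivalence.
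\end{proof}

\begin{lemma}\label{lem.euler}
Let $E$ be an elementary normal subgroup of $W$, and let $Y$ be an invertible $\wE W\otimes\ul\kappa$-module, with character $e_E$ at level $E$. Suppose that $V\in\RO(E)$ satisfies $\dim V^Q=d(Q)$ for all nontrivial $p$-toral $Q\le E$. Define $\varepsilon$ and $\omega$ as in \textup{(A2)}, using $m(M)=(\dim V^M-\dim V^E)/\nu$. Then $\pi^E_{\dim V}\tate Y$ is a line, on which $g\in W$ acts by $\omega(g)e_E(g)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.model}, the restriction of $Y$ to $E$ is $S^V\otimes\wE W\otimes\ul\kappa$. So $\pi_*^E\tate Y$ is free over $\widehat H^{-*}(E;\kappa)$ on an orientation class $\mu$ of degree $\dim V$. Since $\widehat H^0(E;\kappa)=\kappa$, the group in question is a line.

Consider the $W$-equivariant map
\[
\pi_*^E\tate Y\longrightarrow\pi_*\Phi^E\tate Y\cong\pi_*\Phi^E\tate\kappa\otimes_\kappa\cL_E(Y).
\]
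The ring $\pi_{-*}\Phi^E\tate\kappa$ is obtained from $H^*(BE;\kappa)$ by inverting the Euler classes of the nontrivial irreducible representations. Up to nonzero scalars these are the $\ell_M$, placed in degree $\nu$.

For such an irreducible representation $U$, the inclusion $S^0\to S^U$ is the Euler class times the orientation class, and it is the identity on $E$-fixedpoints. By multiplicativity, $\mu$ maps to $\varepsilon^{-1}\otimes l$ for some $l\ne0$. The element $g$ acts on $H^*(BE;\kappa)$ by pullback along $c_g^{-1}$. So it multiplies $\varepsilon^{-1}$ by $\omega(g)$, and it multiplies $l$ by $e_E(g)$.
\end{proof}

\begin{notation}\label{notn.VE}
Let $E$ be elementary, and suppose that the numbers $m(M)=(d(M)-d(E))/\nu$ are integers. Choose irreducible real representations $\lambda_M$ with kernel $M$, and put $V_E=\RR^{d(E)}+\sum_Mm(M)\lambda_M$. The equation in (A1) for $E/Q$ at level $Q$ says that $\dim V_E^Q=d(Q)$.
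\end{notation}

\begin{prop}\label{prop.linear}
Let $P$ be $p$-toral, and let $(d,e)$ be a type on the $P$-ring $\ul\kappa$ that satisfies \textup{(A1)}. Then there is a $V\in\RO(P)$ with $\dim V^Q=d(Q)$ for all $p$-toral $Q\le P$.
\end{prop}

\begin{proof}
If $p=0$ and $P\ne1$, take $V_P$. If $P$ is finite, then (A1) at all levels gives the classical Borel--Smith conditions. Every conjugation-invariant function satisfying these conditions on a finite $p$-group is the dimension function of a virtual real representation \cite[Theorem III.5.4]{tD} (see also \cite{DH}).

So let $p>0$ and let $T$ be the identity component of $P$. Put $T_n=T[p^n]$ and $T_\infty=\bigcup T_n$. The group $T/T_\infty$ is uniquely $p$-divisible, so finite $p$-groups have no higher cohomology with coefficients in it. Hence for large $n$ there are increasing finite $p$-subgroups $P_n$ with $P_nT=P$ and $P_n\cap T=T_n$, and every finite $p$-subgroup is conjugate into some $P_n$.

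Form a tree with root $P$, in which the children of $Q$ are Sylow subgroups of the finitely many proper subgroups excluded in (T2) at level $Q$. By K\"onig's lemma the tree is finite. Descending it shows that $d(Q)$ depends only on the set of vertices to which $Q$ is subconjugate. In particular:
\begin{itemize}
\item[$(*)$] if $Q\le Q'$ and $d(Q)\ne d(Q')$, then a conjugate of some vertex contains $Q$ but not $Q'$.
\end{itemize}
Intersecting the conjugates of the vertices with $T$ gives a finite $P$-invariant set $\cM$ of $p$-toral subgroups of $T$. Take $n$ so large that $M\mapsto M\cap T_n$ is injective on $\cM$, and that the image of $T_n$ in each $T/M$ contains all of the $p^2$-torsion.

Choose $U\in\RO(P_n)$ with dimension function $d$. For $D\le T_n$ with cyclic quotient, let $N_D$ be its normalizer in $P_n$. Let $U_D\in\RO(N_D)$ be the sum of the $T_n$-isotypic parts of $U$ with kernel $D$. Then $U=\sum\Ind_{N_D}^{P_n}U_D$, summed over conjugacy classes of $D$. The term $D=T_n$ is inflated from $P/T$, so it extends to $P$.

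For $D\ne T_n$, let $D^+/D$ be the subgroup of order $p$ in $T_n/D$. Then
\[
\dim U_D^Q=d(QD)-d(QD^+)\qquad(Q\le N_D).
\]
If this vanishes identically, we discard the term; by the Mackey formula this does not change the dimension function of $U$. Otherwise $(*)$ gives $D=M\cap T_n$ for some $M\in\cM$. By the choice of $n$, the group $T/M$ is a circle, $|T_n/D|\geq4$, and $N_P(M)=N_DT$.

The group $N_D$ acts on this circle through $\pm1$, so every real irreducible constituent of $U_D$ is isotypic for $T_n/D$. Replace each constituent by a Galois conjugate on which $T_n/D\subset T/M\cong U(1)$ acts by the standard rotations. This preserves its dimension function. It now has a complex structure $J$ such that $e^{i\phi}\in T_n/D$ acts by $\cos\phi+J\sin\phi$. An element of $N_D$ commutes or anticommutes with $J$ according to its action on the circle. So the same formula extends the representation to $N_DT$, and we induce it to $P$.

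We have found $V_n\in\RO(P)$ with dimension function $d$ on $P_n$, all of whose $T$-weights have kernel in $\cM$. Only finitely many irreducible representations of $P$ have such weights. They span a lattice $\Lambda$ that is independent of $n$. The subgroups $\Lambda_n\le\Lambda$ of elements with zero dimension function on $P_n$ are saturated and decreasing, so they stabilize at some $n_0$. For $n\ge n_0$ we have $V_n-V_{n_0}\in\Lambda_{n_0}=\Lambda_n$. Hence $V=V_{n_0}$ has the required dimension at every finite $p$-subgroup.

Finally, let $Q$ be any $p$-toral subgroup, with finite approximations $Q_n$ as above. For $L<Q$ the compact sets $(Q/L)^{Q_n}$ decrease and have empty intersection. So $Q_n$ is generic in $Q$ for large $n$, and $d(Q)=d(Q_n)=\dim V^{Q_n}=\dim V^Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.necessary}]
By Notation \ref{notn.xQ}, it suffices to check the conditions for an invertible $\ul k$-module $X$ at the closed point $x$ of level $1$. For (A1) and (A2) we may take $k=\kappa$.

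Let $P$ be elementary, $C_4$ or $Q_8$. By induction on rank and order, there is a $V\in\RO(P)$ with $\dim V^Q=d(Q)$ for all nontrivial $p$-toral $Q$. Namely, take $\RR^{d(P)}$ if $P$ is elementary of rank one, $V_P$ if it is elementary of higher rank, and the inflation of $V_{P/Z}$ in the other two cases. Over $P$ we have $\bor X\simeq\Sigma^{d(1)}\bor\kappa$, while Lemma \ref{lem.model} gives $\tate X\simeq\Sigma^{\dim V}\tate\kappa$. So $\widehat H^*(P;\kappa)$ has a unit in degree $d(1)-\dim V$. The degree of a unit is divisible by $\nu$ in rank one, by $2$ for $C_4$, and by $4$ for $Q_8$. In rank at least two it is zero, because the Betti numbers of $BP$ are unbounded. This proves (A1).

For (A2), apply Lemma \ref{lem.euler} to $\wE W\otimes X$ and $V_E$, restricting to the normalizer of $E$. The line $\pi^E_{d(1)}\tate X$ is $\cL_1(X)$, on which $g$ acts by $e_x(g)$.

For (A3), we may assume $g\neq1$. By Proposition \ref{prop.linear} and Lemma \ref{lem.model}, $X\simeq S^V\otimes\ul k$ over $\langle g\rangle$. So $g$ acts on a generator of $\cL_1(X)$ by $\det V(g)=(-1)^{d(1)-d(\langle g\rangle)}$.
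\end{proof}

\part{Realization}\label{part.two}

\section{Extension across a stratum}\label{sec.extension}

In this section, we prove the local form of the inductive step.

\begin{theorem}\label{thm.extension}
Let $W$ act on a commutative ring $k$ as in Notation \ref{notn.fixed}, and suppose that $k^W$ is strictly henselian. An admissible type on $\ul k$ that is realized over $\wE W\otimes\ul k$ is realized over $\ul k$.
\end{theorem}

We will use the following version of the isotropy separation square.

\begin{lemma}\label{lem.patch}
Let $H$ be a maximal member of a family $\cF$, and put $W=W(H)$. Let $R$ be a $G$-ring with $\Phi^KR=0$ for all $K\in\cF$ not conjugate to $H$. Let $\Phi^H_\gen R\to S$ be a map of $W$-rings that is an underlying equivalence. Then the symmetric monoidal functor
\[
\Mod_R\longrightarrow\Mod_{\wE\cF\otimes R}\times_{\Mod_{\wE W\otimes S}}\Mod_S
\]
is an equivalence.
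\end{lemma}

\begin{proof}
Note that $\Phi_\gen^H\wE\cF=\wE W$. Let $\rho$ be the right adjoint of $\Phi^H_\gen$. It satisfies the projection formula by rigidity, so $\wE\cF\otimes\rho Z\simeq\rho(\wE W\otimes Z)$. Moreover $(\rho Z)^K=\mathrm{map}_W((G/K)^H_+,Z)$. This is the underlying spectrum of $Z$ if $K=H$, and it is zero if $K\in\cF$ is not conjugate to $H$.

The right adjoint of our functor sends a compatible pair $(Y,Z)$ to
\[
X=Y\times_{\rho(\wE W\otimes Z)}\rho Z.
\]
By the above, $\wE\cF\otimes X\simeq Y$, the spectrum $X^H$ is the underlying spectrum of $Z$, and $X^K=0$ for the other $K\in\cF$. So the unit is an equivalence. If $X=0$, then $Y$, $\wE W\otimes Z$ and the underlying spectrum of $Z$ all vanish, and hence $Z=0$. So the right adjoint is conservative, and the adjunction is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.extension}]
Let $\theta=(d,e)$ be the type and put $B=k^W$.

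\emph{Step 1: reduction to a local ring.} The ring $k$ is integral over $B$, and $\pi_0W$ permutes its maximal ideals transitively. Since $B$ is henselian, $k$ is a finite product of local rings. Let $k'$ be one factor, with stabilizer $I$. The residue field of $k'$ is purely inseparable over that of $B$, so $I$ acts trivially on it. The $W$-ring $\ul k$ is coinduced from the $I$-ring $\ul{k'}$, and the two have equivalent module categories \cite[Theorem 5.32]{MNN}. Every point of $\ul k$ is conjugate to a point of $\ul{k'}$, with the same inertia group. So we may replace $(W,k)$ by $(I,k')$.

We are now in the situation of Observation \ref{obs.local}. Let $x$ be the closed point of level $1$, and let $P\le W$ be a Sylow subgroup. Choose $V\in\RO(P)$ as in Proposition \ref{prop.linear}.

\emph{Step 2: normalization at level $1$.} By Theorem \ref{thm.necessary}, we may twist $\theta$ by the type of any invertible $\ul k$-module, adjusting $V$ accordingly. First shift so that $d(1)=0$.

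The character $e_x$ factors through a cyclic quotient $C$ of $W$ whose order is invertible in $B$, and it lifts to a character $C\to B^\times$. The corresponding eigensummand of $\ul k\otimes C_+$ is compact. It is invertible, since all $p$-toral subgroups act trivially on $C$. Twisting by such a summand, we may assume that $e_x=1$.

If $p\ne2$, then $V$ is orientable. Let $p=2$, and regard $\det V$ as a class $o\in H^1(BP;\FF_2)$. On an element $h$ of $2$-power order, $\det V(h)=(-1)^{d(1)-d(\langle h\rangle)}$ depends only on the $W$-conjugacy class of $h$. So $o$ and $go$ agree on $P\cap gPg^{-1}$ for all $g\in W$. By \eqref{eq.dc},
\[
\res^W_P\tr_P^Wo=|N(P)/P|\,o+\sum_in_i\chi(P/L_i)\,o=o.
\]
Thus $\det V$ extends to a real character $\delta$ of $W$. Twisting by $S^{\delta-1}$, we may assume that $V$ is orientable. This changes neither $d(1)$ nor $e_x$.

We claim that $\theta$ is now trivial at every point $y$ of level $1$. If $g\in I(y)$ has $p$-power order, then it is conjugate into $P$, and $e_y(g)=1$ by (A3) and the orientability of $V$. Suppose instead that the order $m$ of $g$ in $\pi_0W$ is invertible in $k$. By (T2) at $x$, the value $e_y(g)$ is an $m$-th root of unity in the local domain $k/y$, with residue $e_x(g)=1$. So it equals $1$. Elements of these two kinds generate $\pi_0I(y)$, which proves the claim.

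\emph{Step 3: trivialization of the Tate construction.} If $P=1$, then all points have level $1$, and $\ul k$ realizes $\theta$. Otherwise, let $Y$ realize $\theta$ over $\wE W\otimes\ul k$. We will show that $\tate Y\simeq\tate k$.

Since $V$ is orientable of dimension zero, Lemma \ref{lem.model} gives a class $f\in\pi_0^P\tate Y$ that trivializes $\tate Y$ over $P$. We claim that $\res^W_P\tr_P^Wf$ is a unit multiple of $f$. The ring $k^P/J_P$ is local, so we may check this after base change to $\kappa$. There, $\pi_0^L\tate Y$ is spanned over $\kappa$ by the restriction of $f$, for every $L\le P$. If $L\ne P$, the transfer of this restriction is $\chi(P/L)f=0$. So \eqref{eq.dc} reduces to
\[
\res^W_P\tr_P^Wf=\sum_{g\in N(P)/P}gf.
\]
Choose an elementary characteristic subgroup $E\le P$: take $P$ itself if $p=0$, the $p$-torsion of the identity component if $p>0$ and $P$ is infinite, and the $p$-torsion of the center otherwise. Restriction $\pi_0^P\tate Y\to\pi_0^E\tate Y$ is an $N(P)$-equivariant isomorphism of lines. By Lemma \ref{lem.euler} and (A2), the element $g$ acts on it by $\omega(g)e_{x_E}(g)=e_x(g)=1$. So the sum is $|N(P)/P|f\ne0$, as claimed.

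Return to the ring $k$, and apply the same argument to a trivialization $f'$ of $\tate Y^{-1}$ over $P$. The product $(\tr_P^Wf)(\tr_P^Wf')\in B/J_W$ restricts to a unit over $P$. So it has nonzero residue and is a unit. Hence $\tate Y\simeq\tate k$.

Now apply Lemma \ref{lem.patch} to $\ul k\to\bor k$ and the family $\{1\}$. The modules $Y$ and $\bor k$ glue to an invertible $\ul k$-module. It has type $\theta$ at nontrivial levels by the choice of $Y$, and at level $1$ by Step 2.
\end{proof}

\section{The exact sequence}\label{sec.main}

In this section, we prove Theorem \ref{intro.A}.

\begin{theorem}\label{thm.main}
For every connective $G$-ring $R$, all admissible types are locally realizable, and the sequence
\[
0\to\Pic(R(G))\to\Pic(R)\to\Adm(R)\xrightarrow{\partial}H^2(R(G))
\]
is exact.
\end{theorem}

\begin{observation}\label{obs.hensel}
We recall three facts from commutative algebra.
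\begin{enumerate}
\item A pair $(B,J)$ is henselian if and only if $1+J$ consists of units and every polynomial $t^n(t-1)+a_nt^n+\dots+a_0$ with all $a_i\in J$ has a root in $1+J$ \cite[Tag 09XI]{St}. So if a ring map $A\to B$ carries a henselian ideal onto an ideal $J$ of $B$, then $(B,J)$ is henselian.
\item For a henselian pair, idempotents lift from $B/J$ in module-finite $B$-algebras. Consequently $\Pic(B)\to\Pic(B/J)$ is surjective, and an Azumaya algebra that splits over $B/J$ splits over $B$. By Gabber's theorem \cite{Ga}, every torsion class in $H^2(B)$ comes from an Azumaya algebra. So $H^2(B)\to H^2(B/J)$ is injective on torsion.
\item If a finite group $\Gamma$ acts on $k$, the kernel of $H^2(k^\Gamma)\to H^2(k)$ is killed by $|\Gamma|$. Indeed, \'etale pushforward along the integral map $f\colon\Spec k\to\Spec k^\Gamma$ is exact \cite[Tag 04C2]{St}. The norm $u\mapsto\prod_ggu$ defines a map $f_*\Gm\to\Gm$ whose restriction to $\Gm$ is the $|\Gamma|$-th power.
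\end{enumerate}
\end{observation}

\begin{prop}\label{prop.realize}
Let $R$ be a connective $G$-ring that satisfies one of the following conditions.
\begin{enumerate}
\item The ring $A=R(G)$ is strictly henselian.
\item Each $W(H)$ acts trivially on $\ol R(H)$, and $\Pic(\ol R(H)/|W(H)|)=0$ whenever $W(H)$ is finite.
\end{enumerate}
Then every admissible type $\theta$ is realized.
\end{prop}

\begin{proof}
Let $\cF$ be a minimal finitely generated family such that $\theta$ is realized over $\wE\cF\otimes R$. Such a family exists, because this ring is zero for the family of all subgroups. Suppose that $\cF$ is nonempty. Choose a maximal $H\in\cF$, and let $\cF^-$ be obtained by removing its conjugacy class. We will realize $\theta$ over $\wE\cF^-\otimes R$. This ring is the filtered colimit of the rings $\wE\cF'\otimes R$ for finitely generated $\cF'\subseteq\cF^-$, so Lemma \ref{lem.compact} will contradict the minimality of $\cF$.

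By Proposition \ref{prop.postnikov}, it suffices to realize $\theta$ over $R'=\tau_{\le0}(\wE\cF^-\otimes R)$. This ring restricts to zero on the members of $\cF^-$. So $\Phi^HR'=(R')^H$ is the discrete ring $k=\ol R(H)$. Put $W=W(H)$, $B=k^W$ and $J=J_W$. The map $\Phi^H_\gen R'\to\ul k$ is an underlying equivalence, and $\theta$ pulls back to an admissible type $\theta_k$ on $\ul k$. By assumption $\theta$ has a realization $Y$ over $\wE\cF\otimes R'$. This gives a realization $Y_k$ of $\theta_k$ over $\wE W\otimes\ul k$.

For a strict henselization $B'$ of $B$, flatness gives $\ul k\otimes_BB'=\ul{k\otimes_BB'}$ and $(k\otimes_BB')^W=B'$. So $\theta_k$ is locally realizable by Theorem \ref{thm.extension}. By Proposition \ref{prop.gerbe}, it has a class $\alpha\in H^2(B)$ that vanishes in $H^2(k)$. This class also vanishes in $H^2(B/J)$, by naturality and the existence of $Y_k$.

We claim that $\alpha=0$ and that $\Pic(B)\to\Pic(B/J)$ is surjective. In case (2) this is immediate, as $B=k$ and $J$ is $|W|k$ or $0$. In case (1), formula \eqref{eq.dc} shows that $A\to B$ carries the ideal $\mathfrak a=\tr_H^GR(H)$ onto $J$. If $\mathfrak a=A$, then $J=B$ and $B$ is a quotient of $A$. So $B$ is strictly henselian or zero, and the claim holds. Otherwise $\mathfrak a$ lies in the maximal ideal of $A$, and $(B,J)$ is henselian by Observation \ref{obs.hensel}(1). The class $\alpha$ is torsion by Observation \ref{obs.hensel}(3), so the claim follows from Observation \ref{obs.hensel}(2).

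Thus $\theta_k$ is realized by an invertible $\ul k$-module $Z$. By Theorem \ref{thm.kernel}, the modules $\wE W\otimes Z$ and $Y_k$ differ by an element of $\Pic(B/J)$. After twisting $Z$ by a lift of this element, they are equivalent. Lemma \ref{lem.patch} now glues $Y$ and $Z$ to an invertible $R'$-module. It has type $\theta$ outside $\cF$ because $Y$ does, and at level $H$ because $Z$ has type $\theta_k$ at level $1$. Every point of $R'$ is conjugate to one of these.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Apply Proposition \ref{prop.realize}(1) to $R_{A'}$ for each strict henselization $A'$ of $R(G)$. This shows that admissible types are locally realizable. The sequence is then defined and exact by Theorems \ref{thm.kernel} and \ref{thm.necessary} and Proposition \ref{prop.gerbe}.
\end{proof}

\section{Some Picard groups}\label{sec.computations}

In this section, we prove Theorems \ref{intro.B} and \ref{intro.C}.

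\begin{theorem}\label{thm.inflated}
For every connective commutative ring spectrum $S$, we have $S_G(G)=A(G)\otimes\pi_0S$, and the map $\partial$ for $S_G$ is zero.
\end{theorem}

\begin{observation}\label{obs.clopen}
Let $f$ be a root of unity of $p$-power order in a reduced ring. Suppose that $f=1$ at every generization of every point of characteristic $p$. Then the closed set $\{f=1\}$ is also open. Indeed, at each of its points $f=1$ in the local ring. This holds by hypothesis in characteristic $p$, and by separability in other characteristics.
\end{observation}

\begin{proof}[Proof of Theorem \ref{thm.inflated}]
Put $k=\pi_0S$. We have $S_G(H)=A(H)\otimes k$ and $\ol{S_G}(H)=k$, with trivial Weyl action. We may take $S=k$ by Proposition \ref{prop.postnikov}. We may also assume that $k$ is reduced, since nil ideals affect neither types nor $H^2$.

An element of $A(H)\otimes k$ is a scalar modulo finitely many proper transfers. So a type amounts to conjugation-invariant data
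\[
d_H\colon\Spec k\to\ZZ\ \text{ (locally constant)},\qquad e_H\colon\pi_0W(H)\to k^\times,
\]
such that $(d_K,e_K)$ is the restriction of $(d_H,e_H)$ for generic $K\le H$. Fix an admissible type $\theta$.

Let $k_0$ be the integral closure of $\ZZ$ in $k$, and let $k_1\subseteq k$ be its localization at $k_0\cap k^\times$. All idempotents and roots of unity of $k$ lie in $k_1$. So $\theta$ comes from a type $\theta_1$ over $k_1$.

We claim that $\Spec k\to\Spec k_1$ is surjective. Let $\mathfrak q$ be a prime of $k_0$ that is not in the image of $\Spec k$. Minimal primes are in the image, so $\mathfrak q$ is maximal and $\mathfrak qk=k$. Hence $(\mathfrak q\cap k')k=k$ for some subring $k'\subseteq k_0$ that is finite over $\ZZ$. Since $k'$ has finite Picard group, the maximal ideal $\mathfrak q\cap k'$ is the radical of a principal ideal $(s)$. Then $s\in\mathfrak q$ is a unit of $k$, so $\mathfrak q$ does not define a point of $\Spec k_1$. This proves the claim.

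The pointwise conditions (A1) and (A2) therefore hold for $\theta_1$. For (A3), let $g\in W(H)$ have $p$-power order. Put $f=e_H(g)$ if $p$ is odd, in which case the sign in (A3) is $+1$ by (A1). Put $f=(-1)^{d_H-d_{H\langle g\rangle}}e_H(g)$ if $p=2$. By Observation \ref{obs.clopen}, the set $\{f=1\}\subseteq\Spec k$ is defined by an idempotent and contains all points of characteristic $p$. By surjectivity the same is true over $k_1$. So $\theta_1$ is admissible.

Each ring $k_1/n$ with $n\ge1$ has dimension at most zero, and hence has trivial Picard group. So Proposition \ref{prop.realize}(2) realizes $\theta_1$, and base change realizes $\theta$.
\end{proof}

For finite $p$-groups, the answer is particularly simple when the fixed loci are connected.

\begin{prop}\label{prop.pgroup}
Let $G$ be a finite $p$-group and $R$ a connective $G$-ring. Suppose that $R$ has a point $x$ of level $1$ and characteristic $p$ with $I(x)=G$. Suppose also that the fixed locus of each $g\in W(H)$ in $\Spec\ol R(H)$ is connected. Then $\Pic(R)\cong\Pic(R(G))\oplus\BS(G)$.
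\end{prop}

\begin{proof}
Taking $g=1$ shows that the degree of an admissible type is constant at each level $H$, with value $d(x_H)$. This function of $H$ lies in $\BS(G)$ by Proposition \ref{prop.linear}, and every element of $\BS(G)$ is realized by a representation sphere. Suppose that $d=0$. By (A3) and Observation \ref{obs.clopen}, the set $\{y:e_y(g)=1\}$ is open and closed in the fixed locus of $g$. It contains $x_H$, so it is the whole fixed locus. Thus $\Adm(R)\cong\BS(G)$ and $\partial=0$. The resulting short exact sequence splits because $\BS(G)$ is free.
\end{proof}

\begin{example}
Take $R=\ZZ_G$ with $G=C_{p^n}$, for any prime $p$. Then $\BS(G)\cong\ZZ^{n+1}$. The Burnside ring is
\[
A(G)=\{(a_0,\dots,a_n)\in\ZZ^{n+1}:a_{s-1}\equiv a_s\bmod p^{n-s+1}\text{ for }1\le s\le n\}.
\]
By Milnor patching, a line bundle over it is given by one unit in each $\ZZ/p^{n-s+1}$, up to the action of $\{\pm1\}^{n+1}$. This recovers \eqref{eq.AMR}, and shows that the formula also holds for $p=2$.
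\end{example}

\begin{example}\label{ex.ku}
Let $R=\tau_{\ge0}KU_G$ for a finite $p$-group $G$, so that $R(H)=RU(H)$. For cyclic $H$ we have $\ol R(H)=\ZZ[\zeta_{|H|}]$, and each fixed locus is either the whole spectrum or the unique prime over $p$. For noncyclic $H$, the ring $\ol R(H)$ is killed by a power of $p$ by Artin induction, so its spectrum is one point. Thus Proposition \ref{prop.pgroup} applies, and gives Theorem \ref{intro.C}(1).

For $R=\mathrm{THH}(k)$ and $G=C_{p^n}$, we have $\ol R(H)=k$ with trivial action, and $R(G)=\mathbb W_{n+1}(k)$ \cite[Theorem 3.3]{HM}. The same proposition gives Theorem \ref{intro.C}(2).
\end{example}

\begin{example}\label{ex.numbers}
Let $R=\ul{\cO_{F'}}$ be as in Theorem \ref{intro.C}(3). The points of level $1$ are the primes $w$ of $\cO_{F'}$, with their usual inertia groups $I_w$. The points of level $Q\ne1$ are the points $w_Q$ with $w\mid p$ and $Q\le I_w$, since at all other primes some proper transfer to $Q$ is surjective.

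An admissible type has a constant degree at level $1$. At a nonzero prime $w\nmid p$, it has an arbitrary character of the cyclic group $I_w$; each such character is a power of the tame character, and so satisfies (T1). At $w\mid p$ all characters are trivial, and conditions (A2) and (A3) follow from (A1). What remains there is the $D_w$-invariant function $Q\mapsto d(w_Q)-d(w)$ in $\BS_0(I_w)$.

This identifies $\Adm(R)$ with the last term of the asserted sequence. Every type is realized over $\ul{F'}$ by a suspension of the unit, and $H^2(\cO_F)\to H^2(F)$ is injective. So $\partial=0$ by naturality, and Theorem \ref{thm.main} gives Theorem \ref{intro.C}(3).
\end{example}

\end{document}
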